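\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\LCT}{LCT}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\title[Log canonical thresholds of threefolds]{On log canonical thresholds of threefolds in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

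\begin{document}

\begin{abstract}
We prove that the set of three dimensional log canonical thresholds in characteristic $p$ is equal to the corresponding set in characteristic zero, as soon as $p$ exceeds an absolute constant. This constant does not depend on the sets of coefficients. We also show that every singularity type of complex klt del Pezzo surfaces occurs in all these characteristics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over the complex numbers, a great deal is known about the set of log canonical thresholds of threefolds. Its largest element below one is $41/42$ \cite{Kol94}, it satisfies the ascending chain condition, and its accumulation points come from surfaces \cite{MP04,HMX14}. The ascending chain condition also holds in characteristic $p>5$ \cite{Bir16}. One would like to know whether the set itself depends on the characteristic.

For smooth surfaces it does not, by a theorem of Ishii \cite{Ish21}. She later recovered one inclusion by lifting divisors and ideals to characteristic zero, but an example of Koll\'ar shows that her lifting theorem fails from dimension three onwards (see \cite{Ish25}). On smooth varieties of any dimension, reduction modulo $p$ can only decrease a threshold \cite{Zhu17}. A given complex pair keeps its threshold modulo all but finitely many primes, but these primes depend on the pair. Thus, spreading out does not produce a single characteristic in which all complex thresholds occur.

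In this paper we solve the problem for threefolds in large characteristic. Throughout, $I\subseteq[0,1]$ and $J\subseteq\R_{\ge0}$ denote sets which contain $0$ and are closed under addition; for $I$, this refers to sums which are at most one. Given an algebraically closed field $k$, let $\LCT_3(k;I,J)$ be the set of positive numbers of the form
\[
\lct(X,B;M)=\sup\{t\mid (X,B+tM)\text{ is log canonical}\},
\]
where $(X,B)$ is a three dimensional log canonical pair over $k$, the coefficients of $B$ lie in $I$, and $M\ne0$ is an $\R$-Cartier divisor with coefficients in $J$. The classical set corresponds to $I=\{0\}$ and $J=\Z_{\ge0}$.

\begin{theorem}\label{t_main}
There is an integer $p_0$ such that the following hold for all $I$ and $J$, and for every algebraically closed field $k$ of characteristic $p$.
\begin{enumerate}
\item If $p>5$, then $\LCT_3(k;I,J)\subseteq\LCT_3(\CC;I,J)$.
\item If $p>p_0$, then $\LCT_3(k;I,J)=\LCT_3(\CC;I,J)$.
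\end{enumerate}
\end{theorem}

No chain condition is imposed on $I$ or $J$, and the thresholds may be arbitrarily small compared with $1/p$. Our proof gives no explicit value for $p_0$, and we do not know whether (2) holds for all $p>5$. We also stress that $X$ is allowed to be singular on both sides; we do not compare the subsets obtained from smooth threefolds.

The harder inclusion is the one from characteristic zero to characteristic $p$. It relies on the following result, or rather on its proof.

\begin{theorem}\label{t_types}
There is an integer $p_0$ such that, for every complex klt del Pezzo surface $S$ and every algebraically closed field $k$ of characteristic $p>p_0$, there is a klt del Pezzo surface over $k$ which has the same Picard number as $S$ and whose minimal resolution has the same weighted dual graph.
\end{theorem}

Earlier work goes in the opposite direction. Cascini, Tanaka and Witaszek \cite{CTW17} showed that, in large characteristic, klt del Pezzo surfaces which are not globally $F$-regular have liftable log resolutions. Liftability for $p>5$ is due to Lacini \cite{Lac24}, who classified the surfaces of Picard number one, to Arvidsson, Bernasconi and Lacini \cite{ABL22}, and to Kawakami \cite{Kaw22}. Together with Theorem~\ref{t_types}, it shows that the list of singularity types of klt del Pezzo surfaces, of any Picard number, is the same in characteristic zero and in all large characteristics.

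\subsection{Sketch of the proof}
The proof of Theorem~\ref{t_main} has three steps.

\begin{enumerate}
\item[(I)] Following \cite{MP04,HMX14}, we translate a threshold either into a numerical relation on $\PP^1$, or into a klt pair $(S,\sum\delta_iC_i)$ on a del Pezzo surface with $K_S+\sum\delta_iC_i\equiv0$. This is done in Section~\ref{s_local}.

\item[(II)] We deform the minimal resolution of a complex klt del Pezzo surface, with all its exceptional curves, to every characteristic $p>p_0$. These surfaces are unbounded. However, using a bounded complement, we obtain all of them from a bounded family, or from Hirzebruch surfaces, by operations which create no new bad primes. See Section~\ref{s_spread}.

\item[(III)] The divisors $C_i$ are unbounded as well, and Bertini's theorem is not available. We deform them only as members of their linear systems, which gives a parameter space $H$ that is smooth over $\Z[1/30]$. Suppose that the pair at a generic point of $H\otimes\FF_p$ is not klt. Then it lifts to characteristic zero together with a non-klt place. As this point has codimension one in $H$, the lifting must be the generic member of $H$. But the generic member is klt, a contradiction. See Section~\ref{s_generic}, where both theorems are proved.
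\end{enumerate}

\section{Preliminaries}

Unless stated otherwise, $k$ is an algebraically closed field of characteristic zero or $p>5$, and $W(k)$ is its ring of Witt vectors in the latter case. We follow \cite{KM98,Kol13} for singularities of pairs. Boundaries are effective $\R$-divisors, and $a(E,X,B)$ denotes the log discrepancy. A \emph{klt del Pezzo surface} is a projective klt surface $S$ with $-K_S$ ample. Such a surface is rational and $\Q$-factorial, and numerical equivalence of $\Q$-divisors on it agrees with $\Q$-linear equivalence. We use freely the minimal model programme and the base point free theorem for surfaces \cite{Tan14,Tan15}.

\subsection{Coefficients and adjunction}
Fix $I$, $J$ and $t>0$. Let $D_t$ consist of $1$ and of all the numbers
\begin{equation}\label{e_coef}
\frac{m-1+f+tj}{m}\le1,\qquad m\in\Z_{>0},\ f\in I,\ j\in J.
\end{equation}
Let $D_t^+\subseteq D_t$ consist of the numbers \eqref{e_coef} with $j>0$. The next lemma is standard (cf.\ \cite[\S4]{MP04}).

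\begin{lemma}\label{l_adj}
Let $(Y,E+\Gamma)$ be a $\Q$-factorial log canonical pair, where $E$ is a prime divisor with normalisation $E^\nu$ and the coefficients of $\Gamma$ lie in $D_t$. Let $\delta$ be the coefficient of the different at a prime divisor $Q$ of $E^\nu$. Then $\delta\in D_t$. If $Q$ maps into a component of $\Gamma$ whose coefficient lies in $D_t^+$, then $\delta\in D_t^+$.
\end{lemma}

\begin{proof}
We localise $Y$ at the image of the generic point of $Q$ and use \cite[3.35--3.45]{Kol13}. If $\Gamma=0$, then $\delta$ is $1$ or $1-1/m$. Otherwise $(Y,E)$ is plt and
\[
\delta=\frac{m-1+\sum\gamma_i}{m},\qquad \sum\gamma_i\le1,
\]
where the $\gamma_i$ are the coefficients of $\Gamma$, each repeated a positive number of times. Write each $\gamma_i$ in the form \eqref{e_coef}, with data $(m_i,f_i,j_i)$, if this is possible, and choose $j_i>0$ if $\gamma_i\in D_t^+$.

Suppose that some $\gamma_i$ has no such form, or that two of the $m_i$ are at least $2$. Then the sum is $1$ or $\frac12+\frac12$, no $\gamma_i$ lies in $D_t^+$, and $\delta=1$. Otherwise we may assume that $m_i=1$ for $i>1$. Then $\delta$ has the form \eqref{e_coef} with data
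\[
\Big(mm_1,\ f_1+m_1\sum_{i>1}f_i,\ j_1+m_1\sum_{i>1}j_i\Big).\qedhere
\]
\end{proof}

\subsection{Surfaces of Fano type}
A smooth projective surface $V$ is \emph{of Fano type} if there is a $\Q$-divisor $\Theta$ such that $(V,\Theta)$ is klt and $-(K_V+\Theta)$ is nef and big. We need two vanishing theorems.

\begin{theorem}\label{t_van}
The following hold over $k$.
\begin{enumerate}
\item Let $V$ be a smooth surface of Fano type, let $\Gamma$ be a $\Q$-divisor such that $(V,\Gamma)$ is klt, and let $D$ be a divisor such that $D-(K_V+\Gamma)$ is nef and big. Then $H^i(V,\OO_V(D))=0$ for $i>0$.
\item Let $S$ be a projective log canonical surface with $\kappa(S,K_S)=-\infty$, and let $D$ be a big $\Z$-divisor. Then $H^0(S,(\Omega^{[1]}_S\otimes\OO_S(-D))^{**})=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $p>5$, see \cite[Theorem 1.1]{ABL22} and \cite[Theorem 1.2]{Kaw22}. In characteristic zero, these are the Kawamata--Viehweg and Bogomolov--Sommese vanishing theorems; for the latter, see \cite{GKKP11,Gra15}.
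\end{proof}

In particular, $H^1(V,\OO_V)=H^2(V,\OO_V)=0$ if $V$ is of Fano type.

\begin{lemma}\label{l_model}
Let $V$ be a smooth projective surface and let $\Theta$ be a $\Q$-divisor such that $(V,\Theta)$ is klt. Assume that $P:=-(K_V+\Theta)$ is nef and big, and has degree zero on every component of $\Theta$. Then $P=-\mu^*K_S$ for a birational morphism $\mu\colon V\to S$ onto a klt del Pezzo surface. Moreover, $\Exc(\mu)$ is simple normal crossing and
\[
H^2(V,T_V(-\log E))=0
\]
for every reduced divisor $E\subseteq\Exc(\mu)$.
\end{lemma}

\begin{proof}
By the base point free theorem, $P$ is semi-ample. It defines a birational morphism $\mu$ which contracts $\Theta$, and the first assertion follows. The singularities of $S$ are rational, so $\Exc(\mu)$ is simple normal crossing. The group in question is dual to $H^0(V,\Omega^1_V(\log E)\otimes\OO_V(K_V))$. This embeds into $H^0(S,(\Omega_S^{[1]}\otimes\OO_S(K_S))^{**})$, which vanishes by Theorem~\ref{t_van}(2).
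\end{proof}

\begin{lemma}\label{l_lift}
Assume that $\operatorname{char}k>5$, and let $V$ be a smooth surface of Fano type. Then $V$ has a smooth projective lifting over $W(k)$ on which every prime divisor of $V$ lifts to a relative effective Cartier divisor.
\end{lemma}

\begin{proof}
Let $-K_V=P+N$ be the Zariski decomposition. If $(V,\Theta)$ is klt and $-(K_V+\Theta)$ is nef and big, then $N\le\Theta$. Thus, Lemma~\ref{l_model} applies to $(V,N)$. Let $E$ be the union of the curves on which $P$ has degree zero. As $H^2(V,T_V(-\log E))$ and $H^2(V,\OO_V)$ vanish, $(V,E)$ has a projective lifting over $W(k)$, and every line bundle extends to it.

If $C$ is a curve not contained in $E$, then $-K_V\cdot C\ge P\cdot C>0$. Hence $H^1(C,\OO_C(C))=0$ by duality, and so $H^1(V,\OO_V(C))=0$. Therefore the section defining $C$ lifts.
\end{proof}

\subsection{Families of surfaces}

\begin{remark}\label{r_down}
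Let $\mathcal W\to T$ be a smooth projective family of surfaces over a regular integral scheme, and let $\mathcal E$ be a relative Cartier divisor whose geometric fibres are $(-1)$-curves. If $\mathcal A$ is sufficiently ample and has degree $d$ on these curves, then $\mathcal A(d\mathcal E)$ and its powers have no higher cohomology on the fibres. Thus, Castelnuovo's construction commutes with base change. It gives a morphism $\mathcal W\to\mathcal W'$ onto a smooth projective family, which is the blow-down on each fibre.

The push-forward of a relative effective Cartier divisor is again one, as $\mathcal W'$ is regular. Push-forward commutes with passing to fibres, because this can be checked outside finitely many points of each fibre.
\end{remark}

\begin{lemma}\label{l_semi}
Let $\mathcal V$ be a smooth projective family of surfaces over a discrete valuation ring $R$, and let $\Gamma$ be an effective $\R$-divisor on $\mathcal V$ whose support does not contain the closed fibre. If the geometric closed fibre of $(\mathcal V,\Gamma)$ is klt, then so is the geometric generic fibre.
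\end{lemma}

\begin{proof}
We recall the argument of \cite{Mus02,Zhu17}. After slightly increasing the coefficients, we may assume that $\Gamma$ is a rational multiple of an effective Cartier divisor $\mathcal D$. For a divisor $D$ on a smooth surface over an algebraically closed field, we have
\[
\lct(D)=2-\sup_m\frac{\dim J_m(D)}{m+1},
\]
where $J_m(D)$ is the $m$-th jet scheme \cite[Theorem B]{Zhu17}. The relative jet scheme $J_m(\mathcal D/R)$ is the spectrum of a non-negatively graded algebra with degree zero part $\OO_{\mathcal D}$. Both $\mathcal D$ and the Proj of this algebra are proper over $R$. Hence the dimension of the generic fibre of $J_m(\mathcal D/R)$ is at most that of its closed fibre.
\end{proof}

\section{From threefolds to del Pezzo surfaces}\label{s_local}

In this section we describe $\LCT_3(k;I,J)$ in terms of curves and surfaces. In characteristic zero, descriptions of this kind are due to M\textsuperscript{c}Kernan--Prokhorov \cite{MP04} and Hacon--M\textsuperscript{c}Kernan--Xu \cite[\S11]{HMX14}. We use their method.

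Fix $I$ and $J$. Let $N_1$ be the set of $t>0$ for which there are $\delta_1,\dots,\delta_s\in D_t$ with $\delta_1\in D_t^+$ and $\sum\delta_i=2$. This set does not involve $k$. Note that $t\in N_1$ whenever $1\in D_t^+$.

Let $N_2(k)$ be the set of $t>0$ for which there exist
\begin{itemize}
\item a klt del Pezzo surface $S$ over $k$,
\item effective $\Z$-divisors $C_1,\dots,C_s$ on $S$, not necessarily prime, with $C_i\equiv-c_iK_S$ for some $c_i\in\Q_{>0}$, and
\item positive numbers $\delta_1,\dots,\delta_s\in D_t$ with $\delta_1\in D_t^+$,
\end{itemize}
such that $\sum\delta_ic_i=1$ and $(S,\sum\delta_iC_i)$ is klt.

\begin{remark}\label{r_field}
The set $N_2(k)$ depends only on the characteristic of $k$. Indeed, we may spread out $S$, the $C_i$ and a log resolution over a variety defined over the algebraic closure of the prime field. We then specialise to a general closed point and extend scalars. The same applies to the existence of a klt del Pezzo surface with given Picard number and dual graph.
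\end{remark}

\begin{proposition}\label{p_local}
We have $\LCT_3(k;I,J)=N_1\cup N_2(k)$.
\end{proposition}

\begin{proof}
We first take $t=\lct(X,B;M)\in\LCT_3(k;I,J)$ with $t\notin N_1$, and show that $t\in N_2(k)$. We will use the following observation several times.

\smallskip
$(*)$ There is no regular projective curve $C$ over a field with a divisor $\Delta_C$ such that $\deg(K_C+\Delta_C)=0$, all coefficients of $\Delta_C$ lie in $D_t$, and one of them lies in $D_t^+$.
\smallskip

Indeed, compute degrees over $H^0(C,\OO_C)$. As $\deg K_C<0$, we would have $\deg K_C=-2$. Repeating each coefficient according to the degree of its point would give $t\in N_1$.

\medskip
\textbf{Step 1.} \emph{There is a projective log canonical surface pair $(T,\Delta)$ with $K_T+\Delta\equiv0$, whose coefficients lie in $D_t$, and one of them in $D_t^+$.}

We may assume that $X$ is affine. Let $f\colon(Y,B_Y)\to(X,B+tM)$ be a crepant $\Q$-factorial dlt model, all of whose exceptional divisors have coefficient one. It exists for $p>5$ by \cite[Theorem 1.6]{Bir16}. By the definition of $t$, some log canonical centre of $(Y,B_Y)$ lies in $\Supp f^*M$. Near its generic point $B_Y$ is reduced, so some component of $f^*M$ has coefficient one in $B_Y$. This component is exceptional, since $1\notin D_t^+$.

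Thus $f^*M=M_Y+F$, where $M_Y$ is the strict transform and $F\ne0$ is effective and exceptional. Let $\eta$ be a generic point of $f(\Supp F)$. The fibre $f^{-1}(\eta)$ is connected, lies in $\Supp f^*M$, and meets both $M_Y$ and $F$. Hence there are a component $E$ of $F$ and a component $Q$ of $E\cap\Supp M_Y$ such that $f(Q)=f(E)=\overline{\{\eta\}}$. As $Y$ is $\Q$-factorial, $Q$ is a divisor on $E$.

Let $T=E^\nu$ and $K_T+\Delta=(K_Y+B_Y)|_T$. By Lemma~\ref{l_adj}, the coefficients of $\Delta$ lie in $D_t$, and those over $Q$ lie in $D_t^+$. If $f(E)$ were a curve, the generic fibre of $T\to f(E)$ would contradict $(*)$. So $f(E)$ is a point, and $(T,\Delta)$ is as required.

\medskip
\textbf{Step 2.} \emph{We have $t\in N_2(k)$.}

After passing to a dlt model, we may assume that $(T,\Delta)$ is $\Q$-factorial and dlt. Let $C$ be a component of $\Delta$ with coefficient in $D_t^+$. This coefficient is less than one. For small $\epsilon>0$, we run a $(K_T+\Delta-\epsilon C)$-MMP. The curve $C$ is positive on each extremal ray, so it is never contracted by a birational step. We end with a Mori fibre space $S\to Z$ on which the image of $C$ is relatively ample. By $(*)$, the base $Z$ is a point.

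Suppose that $\lfloor\Delta\rfloor$ has a component $G$. Then $G$ meets $C$, either at the step where $G$ is contracted or on $S$. Adjunction to $G$ on that model contradicts $(*)$, by Lemma~\ref{l_adj}. Thus $(T,\Delta)$ is klt, and so is its crepant image $(S,\Delta_S)$. As $\rho(S)=1$, the components of $\Delta_S$ show that $t\in N_2(k)$.

\medskip
\textbf{Step 3.} \emph{Conversely, $N_1\cup N_2(k)\subseteq\LCT_3(k;I,J)$.}

If $t\in N_2(k)$, let $(S,\Delta=\sum\delta_iC_i)$ be as in the definition. If $t\in N_1$, we first replace each $\delta_i=1$ which is not of the form \eqref{e_coef} by two copies of $\frac12$. We then take $S=\PP^1$ and distinct points $C_i$. In both cases, write $\delta_i$ in the form \eqref{e_coef} with data $(m_i,f_i,j_i)$ and $j_1>0$. The divisors $C_i$ with $m_i\ge2$ are reduced and have no common components. In the surface case, this holds because $\delta_i\ge\frac12$ and $\lfloor\Delta\rfloor=0$.

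Let $A=\sum\frac1{m_i}C_i$, and consider the cone \cite{Dem88}
\[
g\colon Y=\Spec_S\bigoplus_{n\ge0}\OO_S(\lfloor nA\rfloor)\longrightarrow X=\Spec\bigoplus_{n\ge0}H^0(S,\lfloor nA\rfloor).
\]
Let $\pi\colon Y\to S$ be the projection. The morphism $g$ contracts the zero section $E$ to the vertex, and $\pi^*A\sim_\Q-E$. A prime divisor of $S$ pulls back with multiplicity equal to the denominator of its coefficient in $A$. Hence $G_i:=\frac1{m_i}\pi^*C_i$ is a $\Z$-divisor.

Take a log resolution $\nu\colon S'\to S$, with reduced total boundary $\Sigma$, and write $K_{S'}+\Delta'=\nu^*(K_S+\Delta)$. Construct $\pi'\colon Y'\to S'$ and $E'$ from $\nu^*A$ in the same way. Then $Y'\to Y$ is proper and birational. The pair $(Y',E'+\pi'^{-1}(\Sigma)_{\rm red})$ is toroidal, hence log canonical, and its log canonical divisor is $\pi'^*(K_{S'}+\Sigma)$. Since $\Delta'\le\Sigma$, it follows that
\[
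K_Y+E+\sum(f_i+tj_i)G_i\sim_\R\pi^*(K_S+\Delta)\sim_\R0
\]
and that the pair on the left is log canonical.

Each of $K_S,C_1,\dots,C_s$ is $\Q$-linearly equivalent to a multiple of $A$. Hence $K_X$ and the $g_*G_i$ are $\Q$-Cartier. Set $B=\sum f_ig_*G_i$ and $M=\sum j_ig_*G_i$. Then $(X,B+tM)$ is log canonical, $a(E,X,B+tM)=0$, and the vertex lies in $\Supp M$. So $\lct(X,B;M)=t$. The coefficients of $B$ and $M$ lie in $I$ and $J$, since these sets are closed under addition. If $S=\PP^1$, we finally take the product with $\mathbb A^1$.
\end{proof}

\section{Spreading out klt del Pezzo surfaces}\label{s_spread}

We now deform complex klt del Pezzo surfaces to all large characteristics at once.

\begin{definition}
Let $W$ be a smooth complex projective surface and let $D=\sum D_i$ be a simple normal crossing divisor on it. A \emph{spread of $(W,D)$ beyond $p_0$} consists of
\begin{itemize}
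\item an integral scheme $T$, smooth and of finite type over $\Z$, such that $T\otimes\FF_p\ne\emptyset$ for every prime $p>p_0$,
\item a smooth projective family $\mathcal W\to T$ and a relative simple normal crossing divisor $\sum\mathcal D_i$, where each $\mathcal D_i\to T$ has geometrically irreducible fibres, and
\item a complex point of $T$ whose fibre is $(W,D)$.
\end{itemize}
\end{definition}

\begin{proposition}\label{p_spread}
There is an integer $p_0\ge5$ with the following property. Let $S$ be a complex klt del Pezzo surface, let $\mu\colon V\to S$ be its minimal resolution, with exceptional curves $E_1,\dots,E_r$, and write
\[
K_V+\sum a_jE_j=\mu^*K_S.
\]
Then $(V,\sum E_j)$ has a spread $(\mathcal V,\sum\mathcal E_j)\to T$ beyond $p_0$ such that $-(K_{\mathcal V/T}+\sum a_j\mathcal E_j)$ is nef and big on every geometric fibre.
\end{proposition}

By boundedness of complements (\cite{Sho00}; see also \cite[Theorem 1.7]{Bir19}), there is an integer $n$ such that every complex klt del Pezzo surface $S$ carries a boundary $B_S$ with $(S,B_S)$ log canonical and $n(K_S+B_S)\sim0$. We fix $n$ and set $m_0=2n^3$. We call a log canonical pair $(Y,B)$ with $B\ge0$ and $n(K_Y+B)\sim0$ an \emph{$n$-complement}. Its coefficients lie in $\frac1n\Z$. In this section $\FF_m$ denotes a Hirzebruch surface.

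The next two lemmas use a device from \cite[Proposition 3.2 and Lemma 4.3]{CTW17}: spread out a bounded family, and then blow up strata of the boundary. We also need to blow up other points of the boundary and to add fibres, without losing any prime.

\begin{lemma}\label{l_blow}
Suppose that $(W,D)$ has a spread beyond $p_0$. Let $W'\to W$ be the blow-up of a point $q\in D$, and let $D'$ be the reduced preimage of $D$. Then $(W',D')$ has a spread beyond $p_0$.
\end{lemma}

\begin{proof}
If $q\in D_i\cap D_j$ with $i\neq j$, let $T'$ be the connected component of $\mathcal D_i\cap\mathcal D_j$ which contains $q$. It is finite and \'etale over $T$. If $q$ lies only on $D_i$, let $T'=\mathcal D_i\setminus\bigcup_{j\ne i}\mathcal D_j$. In both cases $T'$ is integral, and $T'\to T$ is smooth and surjective. We base change to $T'$ and blow up the tautological section.
\end{proof}

\begin{lemma}\label{l_bdd}
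There is an integer $p_0\ge5$ with the following property. Let $(Y,B)$ be a complex $n$-complement and let $\Phi$ be a reduced divisor on $Y$. Assume that either
\begin{enumerate}
\item $Y$ is a del Pezzo surface with canonical singularities and $\Phi=0$, or
\item $Y=\FF_m$ with $m\le m_0$, and $\Phi$ is a union of any number of fibres.
\end{enumerate}
Then there are a resolution $\widetilde Y\to Y$ and a simple normal crossing divisor $D$ on $\widetilde Y$, containing the exceptional locus and the preimage of $\Supp B\cup\Phi$, such that $(\widetilde Y,D)$ has a spread beyond $p_0$.
\end{lemma}

\begin{proof}
In case (2), call a fibre \emph{special} if it lies in $\Supp B$, or if the horizontal part of $\Supp B$ is not \'etale over the corresponding point of $\PP^1$. Let $R$ be the union of $\Supp B$ and the special fibres. In case (1), let $R=\Supp B$.

The surfaces $Y$ are bounded and $nB\in|-nK_Y|$. Hence the pairs $(Y,R)$ occur among the complex fibres of a family of finite type over $\Q$. We resolve the geometric generic fibres, pass to finite \'etale covers of open subsets, and use noetherian induction. This gives finitely many families of log resolutions over smooth $\Q$-varieties, in which all components of the boundary have geometrically irreducible fibres. In case (2), we may arrange that, over each base $T$, the special fibres lie over disjoint sections of $\PP^1_T$, and that over the complement $U\subseteq\PP^1_T$ of these sections the resolution is an isomorphism and $R$ is \'etale. We extend these finitely many families, with these properties, over integral smooth $\Z$-schemes. Each of these schemes misses only finitely many primes, and we choose $p_0$ larger than all of them.

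It remains to add the non-special fibres in $\Phi$, say $l$ of them. For this we replace $T$ by the scheme of $l$-tuples of distinct points of $U$ over $T$. It is smooth over $T$ with non-empty geometrically irreducible fibres, so no prime is lost.
\end{proof}

The following lemma deals with Hirzebruch surfaces of large index.

\begin{lemma}\label{l_ruled}
Let $(V,B_V)$ be a complex $n$-complement with $V$ smooth and projective, and let $V\to\PP^1$ be a morphism with general fibre $\PP^1$. Then one of the following holds.
\begin{enumerate}
\item $(V,B_V)$ is crepant birational over $\PP^1$ to an $n$-complement $(\FF_m,B)$ with $m\le m_0$.
\item There is a section $\sigma\subseteq V$ such that every horizontal component $\Sigma\ne\sigma$ of $B_V$ is linearly equivalent to an effective divisor supported on $\sigma$ and on fibres.
\end{enumerate}
\end{lemma}

\begin{proof}
Contract $V$ over $\PP^1$ to $Y=\FF_m$, and let $B$ be the image of $B_V$. We may assume that $m>m_0$. Let $b$ be the coefficient in $B$ of the negative section $\sigma$. Then
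\[
0=(K_Y+B)\cdot\sigma\ge m-2-bm.
\]
Thus $b>1-\frac1n$, and so $b=1$. Write $B=\sigma+B^h+B^v$, with $B^h$ horizontal and $B^v$ vertical. We have $B^h\cdot F=1$ for a fibre $F$, and hence $\mult_qB^h\le1$ for every point $q$.

The elementary transformation at a point $q$ with $\mult_qB\ge1$ produces a crepant birational $n$-complement, in which the new fibre has coefficient $\mult_qB-1$. We use it in two ways.

First, we transform at points of $\sigma\cap B^h$. This increases $m$ and decreases $B^h\cdot\sigma$ by at least $\frac1n$. So we may assume that $B^h$ is disjoint from $\sigma$. Next, if $\mult_qB^h=1$, then $q\notin\sigma$ and the transformation at $q$ decreases $m$ by one. The strict transform of $B^h$ misses the contracted fibre, so $B^h$ remains disjoint from $\sigma$. We repeat this step. Either we reach $m=m_0$, and (1) holds, or we stop with
\[
m>m_0,\qquad B^h\cap\sigma=\emptyset,\qquad \mult_qB^h\le1-\tfrac1n\ \text{ for all }q.
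\]

Assume the latter. By adjunction, $B^v\cdot\sigma=2$. Thus $\Phi:=\Supp B^v$ consists of at most $2n$ fibres. We claim that every vertical curve $G$ on $V$ satisfies
\begin{equation}\label{e_ord}
\ord_GB^h\le n\ord_G\Phi .
\end{equation}
We may assume that the centre of $G$ on $Y$ is a point of $B^h$, and so does not lie on $\sigma$. The divisor $(1+\frac1n)B^h$ has multiplicity at most one everywhere. Hence $(Y,(1+\frac1n)B^h)$ is canonical \cite[Theorem 4.5]{KM98}, and
\[
a(G,Y,0)\ge1+(1+\tfrac1n)\ord_GB^h .
\]
On the other hand, as $B_V\ge0$, we have
\[
a(G,Y,0)-\ord_GB^h-\ord_GB^v=a(G,Y,B)\le1 .
\]
These two inequalities imply \eqref{e_ord}.

Let $\Sigma$ be a component of $B^h$. Its coefficient is at least $\frac1n$, so $\ord_G\Sigma\le n^2\ord_G\Phi$. Since $\Sigma$ is disjoint from $\sigma$, we have $\Sigma\sim d\sigma+dmF$ for some $d\ge1$. As $m>2n^3$, there is a rational function $\varphi$ whose divisor on $Y$ is $d\sigma+n^2\Phi+\Phi'-\Sigma$, with $\Phi'$ effective and vertical. Then $\ord_G\varphi\ge0$ for every vertical curve $G$ on $V$. The horizontal part of the divisor of $\varphi$ on $V$ is $d\sigma-\Sigma$. Thus (2) holds.
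\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_spread}]
Let $p_0$ be as in Lemma~\ref{l_bdd}. Choose an $n$-complement $(S,B_S)$, and let $(V,B_V)$ be its crepant pull-back. Then
\[
B_V=\sum a_jE_j+\mu^*B_S\ge0,\qquad P:=-\mu^*K_S\equiv\mu^*B_S .
\]

\textbf{Claim:} There are a birational morphism $h\colon W\to V$ from a smooth surface and a simple normal crossing divisor $D$ on $W$ such that
\begin{enumerate}
\item[(a)] $(W,D)$ has a spread beyond $p_0$,
\item[(b)] $D$ contains $\Exc(h)$ and the strict transforms of all the $E_j$, and
\item[(c)] $h^*P$ is numerically equivalent to an effective $\Q$-divisor supported on $D$.
\end{enumerate}

Assume the Claim for the moment. The morphism $h$ is a sequence of contractions of $(-1)$-curves, and by (b) each of them is the image of a component of $D$. In the spread, the corresponding divisor has integral geometric fibres with the same intersection numbers, so all of them are $(-1)$-curves. By Remark~\ref{r_down}, we can perform the contractions one after another over $T$. We obtain a smooth projective family $\mathcal V\to T$ with divisors $\mathcal E_j$. The geometric fibres of $\mathcal E_j$ are integral of arithmetic genus zero, hence smooth. The dual graph of $\sum E_j$ is a forest with simple edges, so $\sum\mathcal E_j$ is relatively simple normal crossing.

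Now consider the pull-back of $-(K_{\mathcal V/T}+\sum a_j\mathcal E_j)$ to a geometric fibre of $\mathcal W\to T$. Numerical equivalences and intersection numbers are constant over $T$. By (c), this class is represented by an effective combination of the fibres of the $\mathcal D_i$. These are irreducible curves, and the class has non-negative degree on each of them. Hence it is nef. Its square is $P^2>0$, so it is big. This proves the Proposition.

We now prove the Claim. If $E_j\not\subseteq\Supp B_V$, then $a_j=0$, so $E_j$ lies over a canonical point of $S$. Let $V\to Z$ be the contraction of all these curves. Then $Z$ has canonical singularities. We run a $K_Z$-MMP and reach a Mori fibre space $Z'$ with canonical singularities. Note that every $E_j$ is either a component of $B_V$ or contracted by $V\to Z'$.

\medskip
\textbf{Case 1:} $\rho(Z')=1$.

Apply Lemma~\ref{l_bdd}(1) to $Y=Z'$ and the image $B$ of $B_V$. We obtain $(\widetilde Y,\widetilde D)$. Every curve on $V$ has log discrepancy at most one with respect to $(Y,B)$. If it is exceptional over $\widetilde Y$, then its centre must therefore lie on $\widetilde D$. We blow up the centres of these finitely many curves repeatedly, until all of them appear. The resulting surface $W$ has a morphism to $V$. Let $D$ be the reduced preimage of $\widetilde D$. Then (a) holds by Lemma~\ref{l_blow}. The divisor $D$ contains every curve which is exceptional over $Y$, as well as the strict transform of $\Supp B$. This gives (b) and (c).

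\medskip
In the remaining cases, $Z'$ is fibred over $\PP^1$. We apply Lemma~\ref{l_ruled} to $V\to Z'\to\PP^1$. Every horizontal $E_j$ is a component of $B_V$, and every vertical $E_j$ lies in a singular fibre.

\medskip
\textbf{Case 2:} (1) of Lemma~\ref{l_ruled} holds.

Let $\Phi\subseteq\FF_m$ be the union of the fibres over which $V\dashrightarrow\FF_m$ is not an isomorphism. Apply Lemma~\ref{l_bdd}(2), and construct $(W,D)$ as in Case 1. Then (a) holds by Lemma~\ref{l_blow}. The divisor $D$ contains every curve which is exceptional over $\FF_m$, and the preimage of $\Supp B\cup\Phi$. This gives (b) and (c).

\medskip
\textbf{Case 3:} (2) of Lemma~\ref{l_ruled} holds.

Every horizontal component $\Sigma\ne\sigma$ of $B_V$ satisfies $\Sigma^2\ge0$, so it is not one of the $E_j$. Moreover, $P\equiv\mu^*B_S$ is equivalent to an effective $\Q$-divisor supported on $\sigma$ and finitely many fibres. Let $W=V$, and let $D$ be the union of $\sigma$, these fibres, and all singular fibres. Then (b) and (c) hold. The pair $(V,D)$ is obtained by blowing up boundary points, starting from a Hirzebruch surface with its negative section and finitely many fibres. The latter pair has a spread over the scheme of tuples of distinct points of $\PP^1_\Z$, which misses no prime. So (a) follows from Lemma~\ref{l_blow}.
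\end{proof}

\section{Generic members and proof of the main theorems}\label{s_generic}

Here we construct the parameter space of step (III) and compare its generic members in characteristic zero and in characteristic $p$.

Fix an integer $N$ and rational numbers $a_j$, $c_i$, $c_{ij}$, for $1\le j\le r$ and $1\le i\le s$, such that
\[
0\le a_j<1,\qquad c_i>0,\qquad 0\le a_j+c_{ij}<1 .
\]
We allow $r=0$ or $s=0$.

\begin{definition}\label{d_conf}
A \emph{configuration} $(V;E_j;D_i)$ over $k$ consists of a smooth connected surface $V\subseteq\PP^N_k$ with $H^1(V,\OO_V(1))=0$, a simple normal crossing divisor $E$ with components $E_1,\dots,E_r$, and effective Cartier divisors $D_1,\dots,D_s$, such that
\begin{enumerate}
\item $P:=-(K_V+\sum a_jE_j)$ is nef and big, and $P\cdot E_j=0$ for all $j$, and
\item $D_i\equiv c_iP+\sum_jc_{ij}E_j$ for all $i$.
\end{enumerate}
\end{definition}

No condition is imposed on the singularities of the $D_i$. By (2), we have
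\[
D_i-\Big(K_V+\sum_j(a_j+c_{ij})E_j\Big)\equiv(c_i+1)P .
\]
Thus, Theorem~\ref{t_van}(1) gives
\begin{equation}\label{e_van}
H^q(V,\OO_V(D_i))=0\qquad\text{for }q>0 .
\end{equation}
This uses only the numerical class of $D_i$, and not its effectivity.

\begin{lemma}\label{l_smooth}
Configurations are parametrised by a scheme $\mathcal H$ which is smooth over $\Z[1/30]$. In particular, its connected components are integral and have generic points of characteristic zero.
\end{lemma}

\begin{proof}
We check that configurations form an open subscheme of the Hilbert scheme of surfaces in $\PP^N_{\Z[1/30]}$ equipped with $r+s$ closed subschemes. Only the nefness of $P$ needs an argument. For sufficiently divisible $l>0$, the divisor $lP$ is base point free and has no higher cohomology, by Lemma~\ref{l_model} and Theorem~\ref{t_van}(1). Hence it remains base point free on nearby fibres.

For smoothness, we lift a configuration along a small extension of Artin local rings. The pair $(V,E)$ lifts because $H^2(V,T_V(-\log E))=0$, by Lemma~\ref{l_model}. The line bundles $\OO_V(1)$ and $\OO_V(D_i)$ lift because $H^2(V,\OO_V)=0$. Their sections lift because their first cohomology groups vanish.
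\end{proof}

\begin{lemma}\label{l_gen}
Let $H$ be a connected component of $\mathcal H$, and let $\xi$ be a generic point of $H\otimes\FF_p$. Let $k$ be an algebraic closure of the residue field of $\xi$, and let $(V;E_j;D_i)$ be the corresponding configuration. Let $h\colon V'\to V$ be a birational morphism from a smooth surface of Fano type.

Then there are a lifting $\widetilde h\colon\mathcal V'\to\mathcal V$ of $h$ over $W(k)$, and a lifting to $\mathcal V'$ of each prime divisor of $V'$, with the following properties.
\begin{enumerate}
\item The liftings of the $h$-exceptional curves are contracted by $\widetilde h$.
\item Let $\mathcal E_j$ and $\mathcal D_i$ be the push-forwards of the liftings of the strict transforms of $E_j$ and $D_i$. Then the generic fibre of $(\mathcal V;\mathcal E_j;\mathcal D_i)$ is obtained from the generic member of $H$ by a field extension.
\end{enumerate}
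\end{lemma}

\begin{proof}
Take $\mathcal V'$ as in Lemma~\ref{l_lift}. Choose a lifting of each prime divisor, and extend this choice linearly. By Remark~\ref{r_down}, we can successively contract the liftings of the $h$-exceptional curves. This gives $\widetilde h$ as in (1), and $\mathcal E_j$ and $\mathcal D_i$ are liftings of $E_j$ and $D_i$.

The embedding $V\subseteq\PP^N_k$ extends to $\mathcal V$, since $H^2(V,\OO_V)$ and $H^1(V,\OO_V(1))$ vanish. We obtain a morphism $\Spec W(k)\to H$ which sends the closed point to $\xi$. The image of the generic point has characteristic zero and specialises to $\xi$. As $H$ is smooth over $\Z$, the ring $\OO_{H,\xi}$ is a discrete valuation ring. So this image is the generic point of $H$, and (2) follows.
\end{proof}

Now fix positive real numbers $\delta_i$ with $\sum\delta_ic_i=1$. For a configuration, set
\[
\Gamma=\sum_ja_jE_j+\sum_i\delta_i\Big(D_i-\sum_jc_{ij}E_j\Big).
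\]
Let $\mu\colon V\to S$ be as in Lemma~\ref{l_model}, and let $C_i=\mu_*D_i$. Then $C_i\equiv-c_iK_S$, and $\mu^*C_i=D_i-\sum_jc_{ij}E_j$ because the right hand side is numerically trivial over $S$. Hence $\Gamma\ge0$ and
\begin{equation}\label{e_crep}
K_V+\Gamma=\mu^*\Big(K_S+\sum\delta_iC_i\Big)\equiv0 .
\end{equation}
We call a point of $\mathcal H$ \emph{klt} if the pair $(V,\Gamma)$ over the corresponding geometric point is klt.

\begin{proposition}\label{p_klt}
Suppose that a connected component $H$ of $\mathcal H$ contains a klt point. Then the generic point of $H$ is klt, and so is every generic point of $H\otimes\FF_p$, for every $p>5$.
\end{proposition}

\begin{proof}
For the first assertion, take a discrete valuation ring of the function field of $H$ which is centred at the given klt point, and apply Lemma~\ref{l_semi}.

For the second, we use the notation of Lemma~\ref{l_gen}, and we suppose that $(V,\Gamma)$ is not klt. Let $\Delta=\sum\delta_iC_i$. By \eqref{e_crep}, the number $c=\lct(S,0;\Delta)$ lies in $(0,1]$. Let $F$ be a prime divisor on or over $S$ with $a(F,S,c\Delta)=0$. Choose positive rational numbers $\delta_i'<c\delta_i$, so close to $c\delta_i$ that $\Delta'=\sum\delta_i'C_i$ satisfies $a(F,S,\Delta')\le1$. Then $(S,\Delta')$ is klt and $-(K_S+\Delta')$ is ample.

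The crepant pull-back of $\Delta'$ to $V$ is effective. We repeatedly blow up points at which the crepant boundary has multiplicity at least one. The boundary stays effective. The process stops, since a klt pair has only finitely many exceptional divisors of log discrepancy at most one. We obtain $h\colon V'\to V$, where $V'$ is of Fano type and the crepant pair on $V'$ is terminal. In particular, $F$ is a curve on $V'$.

Write $K_{V'}+\Gamma'=h^*(K_V+\Gamma)$. The coefficient of $F$ in $\Gamma'$ is at least one. Apply Lemma~\ref{l_gen} to $h$, and let $\widetilde\Gamma'$ be the lifting of $\Gamma'$. The divisor $K_{\mathcal V'}+\widetilde\Gamma'$ is numerically trivial on the closed fibre, hence also on the generic fibre. Therefore, on the generic fibre, $(\mathcal V',\widetilde\Gamma')$ is the crepant pull-back of $(\mathcal V,\widetilde h_*\widetilde\Gamma')$. The lifting of $F$ has coefficient at least one, so this pair is not klt. But by Lemma~\ref{l_gen} it is, up to a field extension, the pair attached to the generic point of $H$. This contradicts the first assertion.
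\end{proof}

\begin{lemma}\label{l_meet}
Let $p_0$ be as in Proposition~\ref{p_spread}, and let $S$, $V$, $E_j$, $a_j$ be as in that proposition. Let $D_1,\dots,D_s$ be effective divisors on $V$ which satisfy (2) of Definition~\ref{d_conf}. Then, for a suitable embedding $V\subseteq\PP^N_\CC$, the connected component of $\mathcal H$ containing $(V;E_j;D_i)$ has points in every characteristic $p>p_0$.
\end{lemma}

\begin{proof}
Let $\mathcal V\to T$ be the spread given by Proposition~\ref{p_spread}, restricted to $\Z[1/30]$. We will replace $T$ several times by an integral scheme which is smooth and surjective over it, and lift the complex point each time.

All geometric fibres are of Fano type, so $H^1(\OO)$ and $H^2(\OO)$ vanish on them. Thus $\operatorname{Pic}_{\mathcal V/T}$ is \'etale over $T$. Its connected components are proper over $T$, hence finite. We pass to finite \'etale covers of $T$, and then base change along $\mathcal V\to T$ to obtain a section. After this, each $\OO_V(D_i)$ extends to a line bundle $\mathcal L_i$ on $\mathcal V$.

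The numerical conditions of Definition~\ref{d_conf} hold on every geometric fibre. By \eqref{e_van}, the direct image of $\mathcal L_i$ is locally free and commutes with base change. It is non-zero, as $D_i$ is effective. Passing to the associated projective bundles of divisors, we extend each $D_i$ to a relative effective divisor. Finally, we pass to the frame bundle of the direct image of a sufficiently ample line bundle. This gives a morphism $T\to\mathcal H$. Its image is irreducible, contains the given configuration, and has points in every characteristic $p>p_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_main}]
Let $p_0$ be as in Proposition~\ref{p_spread}. It does not depend on $I$ or $J$. By Proposition~\ref{p_local}, it is enough to compare $N_2(k)$ with $N_2(\CC)$.

Suppose that $t$ lies in one of these two sets, and let $S$, $C_i$, $c_i$, $\delta_i$ be the corresponding data. Let $\mu\colon V\to S$ be the minimal resolution, with $K_V+\sum a_jE_j=\mu^*K_S$. Define $D_i$ and $c_{ij}$ by
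\[
D_i=\Big\lceil\mu^*C_i-\sum_ja_jE_j\Big\rceil=\mu^*C_i+\sum_jc_{ij}E_j .
\]
Then $D_i$ is effective, since $a_j<1$, and $0\le a_j+c_{ij}<1$. After a sufficiently ample embedding of $V$, we obtain a klt point of $\mathcal H$. Let $H$ be the connected component containing it. Conversely, by \eqref{e_crep}, a klt point of $H$ with values in an algebraically closed field $k'$ shows that $t\in N_2(k')$.

Assume that $t\in N_2(k)$ and $p>5$. The generic point of $H$ has characteristic zero by Lemma~\ref{l_smooth}, and it is klt by Proposition~\ref{p_klt}. Thus $t\in N_2(\CC)$ by Remark~\ref{r_field}. This proves (1).

Assume that $t\in N_2(\CC)$ and $p>p_0$. By Lemma~\ref{l_meet}, we may choose the embedding so that $H\otimes\FF_p\ne\emptyset$. The generic points of this fibre are klt by Proposition~\ref{p_klt}. Thus $t\in N_2(k)$ by Remark~\ref{r_field}. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_types}]
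Let $p_0$ be as in Proposition~\ref{p_spread}. We take $s=0$ and apply Lemma~\ref{l_meet} to the minimal resolution of $S$. This gives a component $H$ with $H\otimes\FF_p\ne\emptyset$. As $-K_S$ is ample, there are rational numbers $\epsilon_j>0$ such that $P-\sum\epsilon_jE_j$ is ample on the minimal resolution of $S$. The same divisor is then ample on the geometric generic member of $H$. Hence, on that member, the $E_j$ are the only curves on which $P$ has degree zero.

Let $(V;E_j)$ be the configuration at a geometric generic point of $H\otimes\FF_p$. By Lemma~\ref{l_gen} with $V'=V$, any further curve of $P$-degree zero on $V$ would lift to such a curve on the generic member. So there is none, and the morphism $\mu$ of Lemma~\ref{l_model} contracts exactly the $E_j$.

The intersection matrix of the $E_j$ and the number $\rho(V)=10-K_V^2$ are constant on $H$. Thus $\mu$ is the minimal resolution of a klt del Pezzo surface in characteristic $p$, with the same dual graph and Picard number as $S$. By Remark~\ref{r_field}, such a surface exists over $k$.
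\end{proof}

\end{document}
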